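\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tf}{t_{\rm fin}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[The periodic long-time Boltzmann--Grad limit]
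{A Short Proof of the Periodic\\ Long-Time Boltzmann--Grad Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of the long-time Boltzmann--Grad limit for hard spheres
on the torus in every dimension $d\ge3$. As long as the Boltzmann solution keeps
a Gaussian bound, and for times up to a small multiple of $\log|\log\eps|$, the
rescaled correlations of order at most $|\log\eps|$ are within $\eps^{1/150}$ of
its tensor powers in $L^1$. This contains Hua's theorem for $d\ge4$.

We expand the BBGKY hierarchy around the linear Boltzmann dynamics, in such a
way that a centred particle passes its centring to at most one other particle.
The error terms then form unbranched chains. Each chain ends with a free flight
whose random direction has not yet influenced anything else. The proof uses no
molecules, cutting algorithm, truncated dynamics or bound on the number of
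collisions, and no earlier derivation of the Boltzmann equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Problem and context}

Lanford \cite{Lanford} derived the Boltzmann equation from hard-sphere
dynamics, in the scaling of Grad \cite{Grad58}, for a fraction of the mean free
time; see \cite{CIP,GST} for full accounts. Deng, Hani and Ma removed the
restriction on time, first in $\R^d$ \cite{DHM1} and then on the torus for
$d=2,3$ \cite{DHM2}. They encode collision histories by graphs called molecules
and estimate these by cutting algorithms; \cite{BGSS26} is an exposition. Hua
\cite{Hua} treats the torus for $d\ge4$ by adding geometric estimates and a
restart in time to that framework.

For short-range potentials, Deng, Jiang and Wu \cite{DJW} extend the cutting
algorithm. The preprint \cite{OpenAI} avoids molecules and obtains convergence
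in $\R^3$ for a fixed time and a fixed number of particles, without a rate. Here
we prove Hua's theorem from the beginning, by a different expansion.

\subsection{Main theorem}

Let $\Omega=\T^d\times\R^d$, and let $\cD_k$ be the set of
$Z_k=(x_i,v_i)_{i\le k}\in\Omega^k$ with $|x_i-x_j|>\eps$ for $i\ne j$, where
distances are taken on the torus. Given $\alpha>0$ and a probability density
$n_0$ on $\Omega$, put $\mu=\alpha\eps^{-(d-1)}$. The grand-canonical ensemble
is the random finite configuration $X$ whose law on the $k$-particle sector is
\[
 \frac1{\mathcal Z}\frac{\mu^k}{k!}\,n_0^{\otimes k}\1_{\cD_k}\dd Z_k ,
\]
with $\mathcal Z$ the normalizing constant. It evolves by the flow of hard
spheres of diameter $\eps$. Its rescaled correlations $f_k(t)$ are defined by
\[
 \mathbb E\sum_{i_1,\dots,i_k\ \rm distinct}\phi\bigl(z_{i_1}(t),\dots,z_{i_k}(t)\bigr)
 =\mu^k\int\phi\,f_k(t)\dd Z_k .
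\]
The Boltzmann equation is
\begin{equation}\label{eq:boltzmann}
 (\partial_t+v\cdot\nabla_x)n=\alpha\mathcal Q(n,n)
 =\alpha\int_{\R^d}\int_{\Sph^{d-1}}((v-v_1)\cdot\omega)_+(n'n_1'-nn_1)\dd\omega\dd v_1 ,
\end{equation}
where $v'=v-((v-v_1)\cdot\omega)\omega$ and $v_1'=v+v_1-v'$. A mild solution
satisfies it in integrated form along almost every free trajectory.

\begin{theorem}[Periodic long-time limit]\label{thm:main}
Fix $d\ge3$ and $\beta>0$. There are $c_0,\eps_0>0$, depending only on $d$ and
$\beta$, such that the following holds for $0<\eps\le\eps_0$. Let
$\alpha,A,\tf>0$ satisfy
\begin{equation}\label{eq:range}
 \max(1,\alpha)\max(1,A)\max(1,\tf)\le c_0\log|\log\eps| .
\end{equation}
Let $n$ be a nonnegative, mass-conserving mild solution of \eqref{eq:boltzmann}
on $[0,\tf]$ with $n(0)=n_0$ and
\[
 \sup_{0\le t\le\tf}\|e^{2\beta|v|^2}n(t)\|_\infty\le A,\qquad
 \|e^{2\beta|v|^2}\nabla_xn_0\|_\infty\le A .
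\]
Then, for $0\le t\le\tf$ and $1\le k\le|\log\eps|$,
\[
 \bigl\|f_k(t)-n(t)^{\otimes k}\1_{\cD_k}\bigr\|_{L^1(\Omega^k)}\le\eps^{1/150}.
\]
\end{theorem}

Theorem~1.1 of \cite{Hua} follows. That statement has $d\ge4$, the exponent
$1/(400d)$, and the additional hypothesis
$\max(1,\alpha)\max(1,A)\le c_0\sqrt{\log|\log\eps|}$.

\subsection{Scope of the main result}

The only result we import is the almost-everywhere existence of the hard-sphere
flow (Proposition~\ref{prop:flow}). Several other ideas have earlier sources,
although we prove what we use.

Backward histories are Lanford's pseudo-trajectories, and centred correlations
were studied by Pulvirenti and Simonella \cite{PS}. Time layers with a tower of
cutoffs, and centring instead of re-expanding the kinetic solution, come from
\cite{DHM1}. The linear Boltzmann dynamics of a tagged sphere near equilibrium
was derived for long times in \cite{BGS}. The successive integration in
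Lemma~\ref{lem:accidents} is a simple instance of what \cite{OpenAI} calls
exposure, and the formula behind Lemma~\ref{lem:initial} also appears there.
Lemma~\ref{lem:kinematic} starts from a periodic form of Serre's bound on
velocity jumps \cite{Serre}, which we obtain by a virial argument in the spirit
of \cite{Illner,Denlinger}. The integration over cluster translations in
Lemma~\ref{lem:congestion} is that of \cite{BGSS22}, and
Lemma~\ref{lem:pathwise} is the classical BBGKY series \cite{Simonella} in
pathwise form.

What is new, to our knowledge, is the use of the expansion \eqref{eq:def-g} for
this problem and its analysis by chains.

\subsection{Organization}

Section~\ref{sec:overview} defines the expansion and states the technical
theorem. Section~\ref{sec:setup} treats the flow and the data.
Section~\ref{sec:expansion} reduces the technical theorem to a probability
estimate, which is proved in Section~\ref{sec:chains}.
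Section~\ref{sec:restart} compares the expansion with the true correlations and
proves Theorem~\ref{thm:main}. Section~\ref{sec:scope} records the limits of the
argument.

\section{Main Technical Theorem and Proof Strategy}\label{sec:overview}

\subsection{The recollision obstruction}

Call a particle \emph{centred} if $n$ has been subtracted in its variable. When
every particle is centred, the hierarchy lets one centred particle branch into
two. A large history then contains many recollisions, and each must be shown to
be unlikely, although the outcome of one may aim a particle at the next. The
cutting algorithms address this difficulty.

We avoid it by following the identity
\[
 f\otimes f-n\otimes n=(f-n)\otimes n+f\otimes(f-n),
\]
in which each term has only one centred factor. We never centre the factor $f$
in the last term.

\subsection{Main technical theorem}

We may assume $A\ge1$. Throughout,
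\[
 L=\lceil|\log\eps|\rceil,\quad \Lambda=e^{L^{1/4}},\quad M(v)=e^{-\beta|v|^2},\quad
 \bar t=\max(1,\tf),\quad T=\max(1,\alpha)A\bar t .
\]
Thus $1\le T\le c_0\log L$ and $\Lambda^C=\eps^{-o(1)}$. Constants $C,c>0$
depend only on $d$ and $\beta$, and $\eps$ is small in terms of these. We write
$[k]=\{1,\dots,k\}$ and $\jb v=(1+|v|^2)^{1/2}$.

Let $S(t)$ be transport by the hard-sphere flow on $\cD_k$, with the result
extended by zero to $\Omega^k$. The equation $Dh=F$ means
$h(t)=S(t)h(0)+\int_0^tS(t-s)F(s)\dd s$. For a function $h$ of $k+1$ particles
and $i\le k$, set
\begin{equation}\label{eq:def-C}
 \cC_ih(Z_k)=\alpha\int_{\R^d}\int_{\Sph^{d-1}}u\,h(Z_{k+1}^*)\dd\omega\dd w,
 \qquad u=(w-v_i)\cdot\omega .
\end{equation}
Here $Z_{k+1}^*$ is obtained by adding the particle $(x_i+\eps\omega,w)$ and, if
$u>0$, replacing $(v_i,w)$ by $(v_i+u\omega,w-u\omega)$. With
$\cC=\sum_i\cC_i$, the BBGKY hierarchy reads $Df_k=\cC f_{k+1}$.

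The operator $\cL_ih=\cC_i(h\otimes n(t))$ is the linear Boltzmann operator of
particle $i$ in the background $n$. Put $\cL=\sum_i\cL_i$. We treat $\cC-\cL$ as
a perturbation and define, for $r\ge0$ and $k\ge1$,
\begin{equation}\label{eq:def-g}
 Dg_k^{(r)}=\cL g_k^{(r)}+\cC\bigl(g_{k+1}^{(r-1)}-g_k^{(r-1)}\otimes n\bigr),
 \qquad g_k^{(r)}(0)=\1_{r=0}f_k(0),
\end{equation}
with $g^{(-1)}=0$ and $g_0^{(r)}=\1_{r=0}$. These functions exist and are
symmetric (Section~\ref{sec:expansion}). Centring the particles of $J\subset[k]$
gives
\begin{equation}\label{eq:def-centred}
 g^{(r)}_{k,J}(t,Z_k)=\sum_{J'\subset J}(-1)^{|J'|}\prod_{j\in J'}n(t,z_j)\;
 g^{(r)}_{k-|J'|}(t,Z_{[k]\setminus J'}),\qquad Z_k\in\Omega^k .
\end{equation}

We also need Lanford's operators on a layer $[t-\tau,t]\subset[0,\tf]$. For
$q=k+p>k$, put
\[
 I_{k,q}[h]=\int_{t-\tau<t_p<\dots<t_1<t}S(t-t_1)\,\cC\,S(t_1-t_2)\,\cC\cdots
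 S(t_{p-1}-t_p)\,\cC\,h(t_p)\dd t_1\cdots\mathrm dt_p .
\]
For $h$ independent of time let $Q_{k,q}h=I_{k,q}[s\mapsto S(s-t+\tau)h]$, and
let $Q_{k,k}=S(\tau)$. We define $I^+$ and $Q^+$ in the same way, with $|u|$ in
place of the factor $u$ in \eqref{eq:def-C}.

\begin{theorem}[Bounds on the expansion]\label{thm:technical}
Assume the hypotheses of Theorem~\ref{thm:main}. Let $k\ge1$, $r\ge0$,
$0\le t\le\tf$ and $0\le\tau\le\min(t,L^{-1/6})$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $K=k+r\le\Lambda$, then
$\|g^{(r)}_{k,[k]}(t)\|_1\le\eps^{k/120}L^{-K/100}$.
\item If $q>k$ and $K=q+r$ satisfies $4k\le K\le\Lambda$, then each of
\[
 \bigl\|Q^+_{k,q}|g_q^{(r)}(t-\tau)|\bigr\|_1,\qquad
 \bigl\|I^+_{k,q}[\,|g_q^{(r)}|\,]\bigr\|_1,\qquad
 \bigl\|I^+_{k,q}[\,|g_{q,\{q\}}^{(r)}|\,]\bigr\|_1
\]
is at most $L^{-K/100}$.
\end{enumerate}
\end{theorem}

Part (a) says that a partial sum of the $g^{(r)}$ is nearly a tensor power of
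$n$. Part (b) will show that the same partial sum is very close to the true
correlations.

\subsection{The chain mechanism}

Read \eqref{eq:def-g} backward in time. A particle either scatters off the
background, or creates a centred child and is uncentred from then on. The
centring therefore travels along chains. Apart from small errors, a chain can
end only when its particle touches another one. Its last free flight has a
random direction that has influenced nothing so far. Hence each chain costs a
power of $\eps$, and these costs multiply.

The exception is a chain born next to a third particle. This requires either an
unlikely creation time or two particles with nearly equal velocities. A volume
estimate shows that few particles are in the latter situation.

Histories with $K$ particles weigh $e^{CTK}$ times the square root of a
probability. Put $\eta=L^{-1/4}$. If more than $\eta K$ chains are costly, the
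probability is at most $\eps^{c\eta K}$. Otherwise many parents are drawn from
small sets, of size $O(\eta K)$, and the probability is of order $\eta^{cK}$.
Under \eqref{eq:range}, both bounds beat $e^{CTK}$.

\section{Microscopic Flow and Initial Correlations}\label{sec:setup}

\subsection{The flow and its histories}

\begin{proposition}[Alexander \cite{Alexander}; see also
{\cite[Chapter 4]{CIP}} and, on the torus, \cite{DHM2}]\label{prop:flow}
For $\eps<1/2$ and each $k$, the hard-sphere flow is defined for all times on a
subset of $\cD_k$ of full measure. In a bounded time interval it has finitely
many collisions, which are binary, non-grazing and occur at distinct times. It
preserves Lebesgue measure and kinetic energy.
\end{proposition}

\begin{definition}[History]\label{def:history}
Let $k\ge1$ and $m\ge0$, and declare each of the particles $1,\dots,k+m$
\emph{solid} or \emph{ghost}. A history on $[s,t]$ is given by the states $Z_k$
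of the \emph{roots} $1,\dots,k$ at time $t_0=t$, and by $m$ \emph{events}
\[
 (t_e,a_e,\omega_e,w_e),\qquad t_0>t_1>\dots>t_m>s,\quad a_e<k+e,\quad
 \omega_e\in\Sph^{d-1},\quad w_e\in\R^d .
\]
Time runs downward. Solid particles follow the hard-sphere flow among
themselves, and ghosts move freely. At time $t_e$ the \emph{parent} $a_e$
creates the \emph{child} $k+e$ as in \eqref{eq:def-C}, with $(\omega,w)=(\omega_e,w_e)$;
we write $u_e$ for the corresponding $u$. We discard the history if two solid
particles overlap or the flow is undefined. Its \emph{energy} is
$\cE=\sum_{i\le k}|v_i(t)|^2+\sum_e|w_e|^2$.
\end{definition}

Words such as ``first'' and ``before'' refer to the downward order, unless we
say that time runs forward. The sum of the squared speeds never exceeds $\cE$.
Parent and child move apart after a creation. Equivalently, for forward time,
they have an \emph{incoming contact} with normal speed $|u_e|$.

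\begin{lemma}[Flux formula]\label{lem:flux}
Fix the parents and the solid particles. For every Borel function $\Psi\ge0$ on
histories,
\[
 \int\Psi\dd Z_k\prod_{e=1}^m\eps^{d-1}|u_e|\dd t_e\dd\omega_e\dd w_e
 =\int_{\Omega^{k+m}}\ \sum_{\text{histories equal to $Z$ at time $s$}}\Psi\ \dd Z .
\]
The parameters for which the flow is undefined form a null set.
\end{lemma}

\begin{proof}
Let $m=1$. Cut the parameters into countably many pieces, on each of which the
creation is the only contact of solid particles, or of the new pair, during a
fixed interval $[s',s'']\ni t_1$. Scattering preserves $\dd v_a\dd w$ and $|u|$.
If $v$ is the velocity of the child relative to its parent after the creation,
their relative position at time $s'$ is $\eps\omega-(t_1-s')v$. As a function of
$(t_1,\omega)$ this has Jacobian $\eps^{d-1}|u|$. Now apply
Proposition~\ref{prop:flow} above $s''$ and below $s'$, and sum over the pieces.
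The general case follows by induction on $m$.
\end{proof}

We fix Borel representatives of all functions, that of $n$ being absolutely
continuous along almost every free trajectory. By Lemma~\ref{lem:flux},
identities valid along almost every trajectory hold along almost every history.
We use this without further comment.

\subsection{Initial correlations}

\begin{lemma}[Initial bounds]\label{lem:initial}
We have $\|f_k(t)\|_1\le1$ and $\mathbb E|X|^j\le(\mu+j)^j$. If $Z_k\in\cD_k$
and $b$ particles of $J$ are at distance more than $2\eps$ from all the others,
then $|g^{(0)}_{k,J}(0,Z_k)|\le\eps^{b/2}n_0^{\otimes k}(Z_k)$.
\end{lemma}

\begin{proof}
Let $\chi_i$ be the indicator that $X$ has no point within $\eps$ of $x_i$ at
time $0$. By the definition of the ensemble,
$f_k(0)=n_0^{\otimes k}\1_{\cD_k}\mathbb E\prod_i\chi_i\le n_0^{\otimes k}$. So
the factorial moments of $|X|$ are at most those of a Poisson variable of mean
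$\mu$, which gives the first two claims. On $\cD_k$,
\[
 g^{(0)}_{k,J}(0)=n_0^{\otimes k}\,\mathbb E\prod_{i\notin J}\chi_i\prod_{j\in J}(\chi_j-1).
\]
The product vanishes unless $b$ given disjoint balls of radius $\eps$ are all
occupied. Since $f_b(0)\le n_0^{\otimes b}$, this has probability at most
$(C\mu A\eps^d)^b\le\eps^{b/2}$.
\end{proof}

\subsection{The Boltzmann solution}

The operator $\cC_1$ differs from $\alpha\mathcal Q$ only by the shift
$\eps\omega$. We control the shift with a decreasing Gaussian weight, as in
\cite{DHM1,Hua}.

\begin{lemma}[Defect]\label{lem:defect}
We have $Dn=\cL_1n+\cR$, where $|\cR(t,x,v)|\le\eps^{1/2}M(v)$.
\end{lemma}

\begin{proof}
Let $n^y$ be the spatial translate of $n$ by $y$, and let $h=n^y-n$. Then
$Dh=\alpha\mathcal Q(h,n^y)+\alpha\mathcal Q(n,h)$. Put
$\gamma(t)=2\beta-\beta t/(2\bar t)$ and
$H=\sup_te^{-\lambda_0t}\|e^{\gamma(t)|v|^2}h(t)\|_\infty<\infty$. By
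conservation of energy, the source at time $s$ is at most
$C\alpha A\jb vHe^{\lambda_0s-\gamma(s)|v|^2}$. Integrating in time gives
\[
 H\le A|y|+H\sup_v\frac{C\alpha A\jb v}{\lambda_0+\beta|v|^2/(2\bar t)} .
\]
For $\lambda_0=C'T^2/\bar t$ with $C'$ large, the supremum is at most $1/2$.
Hence $|h|\le2A|y|e^{C'T^2}M^{3/2}$. Since
$\cR=\alpha\mathcal Q(n,n)-\cC_1(n\otimes n)$, we obtain
$|\cR|\le C\alpha A^2e^{C'T^2}\eps\jb vM^{3/2}\le\eps^{1/2}M$.
\end{proof}

\section{Expansion into Histories}\label{sec:expansion}

\subsection{The centred equations}

Write $\cL_i=\cG_i-\nu_i$, where $\cG_i$ is the part of the integral with $u>0$
and $\nu_i\ge0$ is a multiplier. In $\cG_i$ the background is evaluated at the
velocity $w'=w-u\omega$, and $w'\cdot\omega=v_i\cdot\omega$. This gives Grad's
bound \cite{Grad63}: for $\gamma>0$,
\begin{equation}\label{eq:grad}
 u\,e^{-\gamma|w'|^2}\le(|w|+|v_i\cdot\omega|)e^{-\gamma(v_i\cdot\omega)^2}\le C_\gamma\jb w .
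\end{equation}
For $0<\beta'<2\beta$, it follows that $\cG_i$ is bounded in the norm
$\|e^{\beta'\sum_j|v_j|^2}\cdot\|_\infty$. The operator $\cC_i$ loses an
arbitrarily small part of the exponent $\beta'$. By induction on $r$ and Picard
iteration, \eqref{eq:def-g} therefore has a unique solution with finite norm for
every $\beta'<2\beta$. By uniqueness it is symmetric.

Call the particles outside $J$ \emph{plain}. By \eqref{eq:def-centred},
$g^{(r)}_{k,J}$ vanishes if two plain particles overlap, and for $j\in J$
\begin{equation}\label{eq:split}
 g^{(r)}_{k,J}=g^{(r)}_{k,J\setminus\{j\}}-n(z_j)\,g^{(r)}_{k-1,J\setminus\{j\}} .
\end{equation}
In the last term particle $j$ is omitted.

\begin{lemma}[Centred hierarchy]\label{lem:centred}
Along a trajectory of the $k$-particle flow, and as long as no particle of $J$
collides,
\begin{equation}\label{eq:centred}
 \Bigl(\frac{\mathrm d}{\mathrm dt}+\sum_i\nu_i\Bigr)g^{(r)}_{k,J}
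 =\sum_i\cG_ig^{(r)}_{k,J}
 +\sum_i\cC_i\,g^{(r-1)}_{k+1,(J\setminus\{i\})\cup\{k+1\}}
 -\sum_{j\in J}\cR(z_j)\,g^{(r)}_{k-1,J\setminus\{j\}} .
\end{equation}
\end{lemma}

\begin{proof}
Every subconfiguration in \eqref{eq:def-centred} follows its own flow, so we may
differentiate term by term, using \eqref{eq:def-g} and Lemma~\ref{lem:defect}.
Each variable receives $\cL_i$, whether it sits in $g$ or in a factor $n$. The
factors $n$ also produce the last sum. The source of \eqref{eq:def-g} with
parent $i$ has a centred new particle, and it occurs exactly in the terms with
$i\notin J'$. These terms add up to the middle sum.
\end{proof}

\subsection{Schemes and admissible histories}

A \emph{scheme} consists of $k$, $m$ and the following choices. The roots are
all plain or all centred. Each event has one of four types: \emph{plain},
\emph{centred}, \emph{background} or \emph{defect}. The plain events are the
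first $p$ events, and $p=0$ if the roots are centred. The roots and the children
of plain and centred events are called \emph{principal}, and $K$ denotes their
number. Each principal particle is declared solid or ghost. All other particles
are ghosts. For given $k$, $K$ and $m$ there are at most $C^{K+m}$ schemes.

\begin{definition}[Admissible history]\label{def:admissible}
A history on $[0,t]$ is admissible for a scheme if it obeys the following rules,
which give each principal particle, at each time, one of the states plain,
centred or \emph{retired}.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item The roots start in their declared state. The child of a plain or centred
event starts in the state of that name. Parents are principal and not retired.
Plain particles are solid, and plain events occur in $[t-\tau,t]$.
\item At a centred event the parent becomes or stays plain. At a background
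event $u_e>0$ and the parent keeps its state. At a defect event the parent is a
centred ghost, and it retires.
\item As soon as a centred particle is at distance at most $\eps$ from another
principal particle that is not retired, it becomes plain if it is solid, and
retires if it is a ghost. Contact with its parent at the instant of creation
does not count. Changes due at the same instant are made together.
\end{enumerate}
\end{definition}

Put $R=\eps^{2/3}$. Let $b$ be the number of defect events, plus the number of
particles that are centred at time $0$ and then lie farther than $R$ from all
other principal particles.

For each scheme we define a probability $\bP$ under which the following
variables are independent. The root positions and the $\omega_e$ are uniform.
The root velocities and the $w_e$ are Gaussian, with density proportional to
$M^{1/2}$. The gaps $t_{e-1}-t_e$ are exponential with rate $\lambda=m/\bar t$.
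Each $a_e$ is uniform among the $K$ principal labels. We stop the construction,
and call the outcome inadmissible, if some $t_e\le0$, if a parent does not yet
exist, or if the history is discarded. Set
\[
 \Pi=\bE\bigl[\eps^b\,\1_{\rm admissible}\bigr].
\]

\begin{proposition}[Reduction to a probability]\label{prop:reduction}
Each norm in Theorem~\ref{thm:technical} is at most
\[
 C^KA^k\sum_{m\ge0}\Bigl(\frac{CTK}m\Bigr)^m\max\Pi^{1/2}.
\]
The maximum is over the schemes with $k$ roots, $K$ principal particles and $m$
events. The roots are centred in case \textup{(a)} and plain in case
\textup{(b)}. For $m=0$ the power is read as $1$.
\end{proposition}

\begin{proof}
\emph{Step 1: iteration.} Integrate \eqref{eq:centred} downward in time, until
time $0$ or until a centred particle touches another particle. The damping
factor $\exp(-\int\sum\nu_i)$ is at most $1$. Whenever a centred particle
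touches or overlaps another one, as in (R3), apply \eqref{eq:split} to it. Now
iterate.

The three sums in \eqref{eq:centred} produce background, centred and defect
events. The two terms of \eqref{eq:split} make a particle plain or retire it. In
case (b) the iteration is preceded by the creations in $Q^+$ or $I^+$. These are
plain events, except for the last creation in the third norm, which is centred.

In a term of the expansion, declare a principal particle a ghost if it
eventually retires, and solid otherwise. Centred particles have no collisions,
so the principal particles that are not retired move as in
Definition~\ref{def:history}. We thus obtain an admissible history, and the
scheme and history determine the term. At a defect event $\omega_e$ and $w_e$
are dummy variables, which affect only retired and non-principal particles.
Since $g^{(r)}(0)=0$ for $r\ge1$, every term that survives has exactly $K$
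principal particles.

\emph{Step 2: weights.} Each principal particle contributes at most $AM(v)$,
where $v$ is its velocity at retirement or at time $0$. By
Lemmas~\ref{lem:initial} and~\ref{lem:defect}, there is an additional factor
$\eps^{b/2}$. By \eqref{eq:grad} and $n\le AM^2$, a background event contributes
at most $C\alpha A\jb{w_e}M(w_e')$. A plain or centred event contributes
$\alpha|u_e|\le C\alpha\jb{w_e}\jb{v_{a_e}}$, where $v_{a_e}$ is the velocity of
the parent before the creation.

Conservation of energy turns the product of the factors $M$ into the product of
$M$ over the root velocities and the $w_e$. For defect events we insert
$1\le C\int\jb wM(w)\dd\omega\dd w$. So the term is at most
\[
 A^k(CT/\bar t)^m\,\eps^{b/2}\prod_{i\le k}M(v_i(t))\prod_e\jb{w_e}M(w_e)
 \prod_{e\text{ plain or centred}}\jb{v_{a_e}} .
\]

\emph{Step 3: normalization.} On $\{t_m>0\}$ the density of the times under
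$\bP$ is at least $\lambda^me^{-m}$. Each choice of parents has probability
$K^{-m}$. Hence the total contribution of a scheme is at most
\[
 C^KA^k\Bigl(\frac{CTK}m\Bigr)^m\bE\bigl[\eps^{b/2}\1_{\rm admissible}\Upsilon\bigr],
 \qquad \Upsilon=e^{-\beta\cE/4}\prod_{e\text{ plain or centred}}\jb{v_{a_e}} ,
\]
where $\Upsilon=0$ if the construction has stopped. Fix all variables except the
parents, and average over these from the last event to the first. The mean of
$\jb{v_{a_e}}^2$ over $a_e$ is at most $1+\cE/K$. Therefore
\[
 \bE\Upsilon^2\le\bE\,e^{-\beta\cE/2}(1+\cE/K)^K\le C^K .
\]
Now apply the Cauchy--Schwarz inequality and sum over the schemes.

Finally, the iteration converges. Each of the finitely many functions
$g^{(r')}_{k',J}$ involved is bounded by a multiple of $M^{\otimes k'}$. The
same estimates therefore bound the remainder after $m$ events by a constant
independent of $m$ times $(CTK/m)^m$, and this tends to zero.
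\end{proof}

\section{Chain Estimates and Proof of the Main Technical Theorem}\label{sec:chains}

Fix a scheme with $K\le\Lambda$ and $m\le\Lambda^2$. We use the scales
\[
 V=\Lambda^2,\quad R=\eps^{2/3},\quad \sigma=\eps^{1/3},\quad \delta=\eps^{1/6},\quad
 \varrho=16V\eps^{1/3},\quad \eta=L^{-1/4}.
\]
By the exponential Markov inequality,
\begin{equation}\label{eq:energy}
 \bP(\cE>V^2)\le C^{k+m}e^{-\beta V^2/4}\le\eps^K .
\end{equation}

\subsection{A deterministic estimate}

\begin{lemma}[Kinematics]\label{lem:kinematic}
Consider a history on a subinterval of $[0,\bar t]$ with at most $\Lambda$ solid
particles, at most $\Lambda^2$ events and energy at most $V^2$. For any two
particles:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the normal speeds of their incoming contacts add up to at most $\Lambda^C$;
\item the set of times at which they are within distance $R$ and have relative
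speed at least $\delta$ has measure at most $\Lambda^C\eps^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let time run forward. We first show that each velocity has total variation at
most $\Lambda^C$. Choose an even function $\psi$ on $\T^d$ that is smooth away
from $0$ and equals $|x|$ for $|x|\le1/4$. Its periodic extension becomes convex
after adding $C|x|^2$. Between two events consider
\[
 \mathcal I=\sum_{i<j}\nabla\psi(x_i-x_j)\cdot(v_i-v_j),
\]
where the sum is over solid particles. Then $|\mathcal I|\le\Lambda^C$, and
$\mathcal I'\ge-\Lambda^C$ during free flight. At a collision with
$x_i-x_j=\eps\omega$ and normal speed $u$, the velocities jump by $\pm u\omega$,
and $\mathcal I$ jumps by
\[
 2u+u\sum_{l\ne i,j}\omega\cdot\bigl(\nabla\psi(x_i-x_l)-\nabla\psi(x_j-x_l)\bigr)
 \ge2u-C\Lambda\eps u\ge u .
\]
So $\sum u\le\Lambda^C$ between two events. An event changes a velocity by at
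most $2V$, and the claim follows.

Let $y$ be a lift to $\R^d$ of the relative position of the two particles. The
total variation of $y'$ is at most $\Lambda^C$, and $y$ comes within $R$ of at
most $\Lambda^C$ lattice points. Fix one such point $\mathfrak m$.

For (i), suppose that $y=\mathfrak m+\eps\omega$ at an incoming contact with
normal speed $u$, so that $y'\cdot\omega=-u$ on arrival. Since the preceding
contact at $\mathfrak m$, if there is one, $y\cdot\omega$ has not decreased
overall. Hence $y'\cdot\omega\ge0$ somewhere between the two contacts, and $y'$
varies by at least $u$ there. The first contact contributes at most $2V$.
Summing gives (i).

For (ii), cut time into at most $\Lambda^C/\delta$ intervals, inside each of
which $y'$ oscillates by at most $\delta/2$. If $|y'|\ge\delta$ somewhere inside
such an interval, then a fixed component of $y'$ is at least $\delta/2$
throughout it. So $y$ spends time at most $4R/\delta$ of that interval within
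$R$ of $\mathfrak m$. Finally, $R/\delta^2=\eps^{1/3}$.
\end{proof}

\subsection{Particles with nearly equal velocities}

At the event $e$, call one of the particles $1,\dots,k+e-1$ \emph{escorted} if,
just before the creation, another of them has a velocity within $\delta$ of its
own. The event is \emph{congested} if at least $\eta K$ particles are escorted.

\begin{lemma}[Congestion]\label{lem:congestion}
If $m\le K\log L$, then
$\bP(\cE\le V^2\text{ and some event is congested})\le L^{-K}$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of outcomes with $\cE\le V^2$ for which the event
$l+1$ is reached and is congested. Put $q=k+l$. Given the roots, the previous
events and $(t_e,a_e,\omega_e)$, the variable $u_e$ has a bounded density. Hence
$\bE\prod_{e\le l}|u_e|^{-1/2}\le C^l$, where the product is read as zero if the
construction has stopped. By H\"older's inequality,
\begin{equation}\label{eq:holder}
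 \bP(\mathcal A)\le C^m\Bigl(\bE\,\1_{\mathcal A}\prod_{e\le l}u_e^2\Bigr)^{1/5}.
\end{equation}

Fix $s=t_{l+1}$, the parents, and the signs of $u_1,\dots,u_l$. These choices
and the densities of $\bP$ cost a factor $\Lambda^{C(k+m)}$. By
Lemma~\ref{lem:flux}, it remains to bound
\begin{equation}\label{eq:forward}
 \eps^{-(d-1)l}\int_{\mathcal V}\int_{\T^{dq}}\ \sum_{\text{histories}}\
 \prod_{e\le l}|u_e|\ \dd x\dd v .
\end{equation}
The sum is over the histories with $l$ events that equal $(x,v)$ at time $s$.
The set $\mathcal V\subset\R^{dq}$ consists of the $v$ with $|v|\le V$ and at
least $\eta K$ escorted particles. For such $v$, the graph of pairs of
$\delta$-close velocities contains a forest with at least $\eta K/2$ edges. Thus
\[
 |\mathcal V|\le\Lambda^{Cq}\delta^{d\eta K/2}.
\]

Let $U=\Lambda^C$ be the bound in Lemma~\ref{lem:kinematic}(i). For
$\xi\in[0,U]^l$, define a motion forward in time from $(x,v)$ as follows. Solid
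particles collide and ghosts move freely. Particle $k+e$ is deleted at the first
incoming contact with $a_e$ at which the normal speeds of the incoming contacts
of this pair, summed since time $s$, exceed $\xi_e$. At that moment $a_e$ is
deflected if and only if $u_e$ has the positive sign.

Each history in \eqref{eq:forward} is reproduced by all $\xi$ in a box with
sides $|u_1|,\dots,|u_l|$, and distinct histories have disjoint boxes. So the
sum in \eqref{eq:forward} is at most the volume of the set of $\xi$ for which
all $l$ deletions occur by time $t$.

Now fix $\xi$ and $v$. Link two particles when they come into contact and are
either both solid, or parent and child. Until it merges with another one, a
cluster of linked particles moves autonomously, and its motion commutes with
translations. The parent--child pairs form a forest with $l$ edges, so $l$
deletions require at least $l$ mergers.

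Fix the pairs that produce the first $l$ mergers, in at most $q^{2l}$ ways.
Their relative positions $y_1,\dots,y_l$ at time $s$ are part of a
volume-preserving coordinate system on $\T^{dq}$. Given $y_1,\dots,y_{j-1}$, the
motions of the two clusters in the $j$th merger are known up to translation.
Hence $y_j$ lies within $\eps$ of a known curve of length at most $2V\bar t$.
Integrating $y_l,\dots,y_1$ in turn bounds the measure of the relevant $x$ by
$(\Lambda^C\eps^{d-1})^l$.

Therefore \eqref{eq:forward} is at most $\Lambda^{Cq}\delta^{d\eta K/2}$, and
\eqref{eq:holder} gives
\[
 \bP(\mathcal A)\le\exp\bigl(CKL^{1/4}\log L-cKL^{3/4}\bigr).
\]
Summing over $l<m$ proves the lemma.
\end{proof}

\subsection{Chains and accidents}

Consider an admissible history. A centred event is a \emph{birth} if its parent
was plain, and a \emph{relay} if its parent was centred. Each centred root and
each birth starts a \emph{chain}. The chain follows its centred particle, and at
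a relay it passes to the child. It ends by (R3), at a defect event, or at time
$0$. Different chains consist of different particles.

The \emph{events of a chain} are its birth, its relays, and the background
events of its current particle. They cut the chain into straight
\emph{segments}. A segment starts at an event, or at time $t$ in the case of a
\emph{root segment}. Inside a segment, the particle is the parent of no event
and touches no solid particle.

An event $e$ is \emph{ill-timed} if $t_{e-1}-t_e<\sigma$, if $t_e<\sigma$, or if
at time $t_e$ two of the particles $1,\dots,k+e-1$ are within distance $R$ and
have relative speed at least $\delta$.

\begin{definition}[Accident]
A chain has an accident if one of the following holds.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item It contributes to $b$.
\item For one of its events $e$, the event $e$ or $e+1$ is ill-timed.
\item At a time $s$ in one of its segments, endpoints included, its particle $i$
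is close to a \emph{target} $i'\ne i$. The target is a principal particle that
is a root or was created at a time greater than $s$. Closeness means
$|x_i(s)-x_{i'}(s)|\le R$ for a root segment, and
\[
 |x_i(s)-x_{i'}(s)|\le\varrho\,(t_e-s),\qquad t_e-s\ge\eps ,
\]
for a segment that starts at the event $e$.
\end{enumerate}
\end{definition}

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
If $\cE\le V^2$, a chain without an accident starts at a birth with an escorted
parent and has no other event.
\end{lemma}

\begin{proof}
Take a chain without an accident. Suppose that one of its segments ends at an
event of the chain, or at time $0$. Then
\begin{equation}\label{eq:isolated}
 \text{at that time no previously existing principal particle is within $R$ of its particle.}
\end{equation}
Indeed, since (A2) fails, the segment is a root segment or lasts at least
$\sigma$. As $R\le\varrho\sigma$, a neighbour within $R$ would give (A3).

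Since (A1) fails, \eqref{eq:isolated} shows that the chain ends by (R3), at some
time $s$. Unless its particle was created at time $s$, it is then within $2\eps$
of a possible target. This target is the particle it touches, or the parent of
that particle if the latter has just been created. So the last segment is not a
root segment. Let it start at the event $e$.

Suppose that $a_e$ has no other principal particle within $R$ just before the
creation. Since (A2) fails, no event occurs during the next time interval of
length $R/(8V)<\sigma$. In that interval the parent and the centred particle
stay farther than $R/2$ from the other principal particles. They therefore move
freely, and if they are distinct they move apart. Thus $t_e-s\ge R/(8V)$, so
that $2\eps\le\varrho(t_e-s)$. This is (A3), a contradiction.

Hence $a_e$ has a principal neighbour within $R$. By \eqref{eq:isolated}, $e$
must be the birth. It is not ill-timed, so the neighbour escorts $a_e$.
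\end{proof}

\begin{lemma}[Cost of accidents]\label{lem:accidents}
Let $0<H\le K$. The contribution to $\Pi$ of the histories with $\cE>V^2$, or
with accidents on at least $H$ chains, is at most $\eps^{H/30}$.
\end{lemma}

\begin{proof}
By \eqref{eq:energy} we may assume $\cE\le V^2$. Put $j=\lceil H/6\rceil$. An
ill-timed event accounts for at most two chains. So $b\ge j$, or there are $j$
ill-timed events, or at least $H/2$ chains satisfy (A3). The first case
contributes at most $\eps^j$.

\emph{Ill-timed events.} Given the roots and the events before $e$, the
ill-timed values of $t_e$ have measure at most $\Lambda^C\eps^{1/3}$, by
Lemma~\ref{lem:kinematic}(ii). The conditional density of $t_e$ is at most
$\lambda\le\Lambda^2$. There are at most $m^j$ choices of $j$ events, so the
second case has probability at most $(\Lambda^C\eps^{1/3})^j$.

\emph{One segment and a given target.} Attach to each segment a \emph{free
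variable}. For a root segment it is the position of the root. For a segment
starting at a centred event it is the component $w_e^\perp$ of $w_e$ orthogonal
to $\omega_e$. For a segment starting at a background event it is
$(\omega_e,w_e)$. The free variable affects no other principal particle at the
start of the segment. In particular, $u_e$ and the new velocity of the parent at
a centred event do not depend on $w_e^\perp$.

Fix a curve $y$ of speed at most $V$, and all the starting data of the segment
except its free variable. We claim that
\begin{equation}\label{eq:one-segment}
 \bP\bigl(\text{the segment has speed at most $V$ and is close to $y$ as in (A3)}\bigr)
 \le\Lambda^C\eps^{2/9}.
\end{equation}
For a root segment, the starting position must lie within $R$ of a curve of
length at most $2V\bar t$. This has probability at most $\Lambda^CR^{d-1}$.

Otherwise the starting position $x$ is fixed. Let $v$ be the velocity of the
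segment, and put $\theta_l=\eps(1+\varrho/V)^l$. At most $\Lambda^C/\varrho$ of
these numbers lie below $\bar t$. If (A3) holds with
$\theta_l\le t_e-s\le\theta_{l+1}$, then
\[
 |x-\theta_lv-y(t_e-\theta_l)|\le\varrho\theta_{l+1}+2V(\theta_{l+1}-\theta_l)
 \le4\varrho\theta_l
\]
on the torus. At most $\Lambda^C$ lattice translates are relevant. So $v$ lies
in a fixed union $E$ of at most $\Lambda^C/\varrho$ balls of radius $4\varrho$.

At a centred event, $v$ is Gaussian on a fixed hyperplane. Hence $v\in E$ has
probability at most $\Lambda^C\varrho^{d-2}$. At a background event,
$v=v_{a_e}+u_e\omega_e$ has density at most $C|v-v_{a_e}|^{1-d}$. Hence $v\in E$
has probability at most $C|E|^{1/d}\le\Lambda^C\varrho^{(d-1)/d}$. Since
$d\ge3$, both bounds are at most $\Lambda^C\varrho^{2/3}$. This proves
\eqref{eq:one-segment}.

\emph{Several segments.} In the third case, choose on each of the chains one
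segment, particle, target and time as in (A3). The particles are distinct, and
each points to one target. A graph with out-degree at most one is
$3$-colourable. We can therefore select $j$ of the segments so that no selected
target is a selected particle. Number them so that their times in (A3) satisfy
$s_1\ge\dots\ge s_j$.

Fix the ordered list of segments, each named by its starting event or root, and
the list of their targets. There are at most $\Lambda^{Cj}$ choices. Condition
on everything except the free variables $\zeta_1,\dots,\zeta_j$ of these
segments, which are then independent.

For a given $l$, run the history with the particles of the segments $l,\dots,j$
erased from the starts of those segments on. Ignore the non-principal particles.
Stop if an erased particle is called as a parent, if the construction fails, or
if a speed exceeds $V$. This auxiliary history depends only on
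$\zeta_1,\dots,\zeta_{l-1}$.

In the situation under consideration, each erased segment that has started at a
time greater than $s_l$ is still running at time $s_l$. Until then it has had no
event and no collision. So on $(s_l,t]$ the auxiliary history agrees with the
actual one for all principal particles that are not erased. It therefore
supplies the path of the $l$th target, which we extend by constants, and the
starting data of the $l$th segment. By \eqref{eq:one-segment}, $\zeta_l$ must
lie in a set of probability at most $\Lambda^C\eps^{2/9}$ that depends only on
$\zeta_1,\dots,\zeta_{l-1}$.

Integrating $\zeta_j,\dots,\zeta_1$ in turn bounds the probability of the third
case by $(\Lambda^C\eps^{2/9})^j$. The three cases and \eqref{eq:energy}
together contribute at most $\eps^{j/5}\le\eps^{H/30}$.
\end{proof}

\subsection{Summation}

\begin{proposition}[Probability of admissibility]\label{prop:probability}
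Consider a scheme with $K\le\Lambda$ and any number $m$ of events.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the roots are centred, then $\Pi\le C^m\eps^{k/30}$.
\item If $K\ge4k$, then $\Pi\le C^mL^{-K/24}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Pi\le1$, we may assume $m\le kL$ in (i) and $m\le K\log L$ in (ii). The
preceding lemmas then apply. If $\cE\le V^2$, every chain that starts at a root
has an accident, by Lemma~\ref{lem:dichotomy}. So (i) follows from
Lemma~\ref{lem:accidents} with $H=k$.

In (ii) we have $m\ge K-k\ge3K/4$. If there are $p\ge K/4$ plain events, then
\[
 \Pi\le\bP(t_p\ge t-\tau)\le\frac{(\lambda\tau)^p}{p!}\le e^m\tau^p\le e^mL^{-K/24}.
\]
Otherwise there are at least $K/2$ centred events. By
Lemma~\ref{lem:congestion}, and Lemma~\ref{lem:accidents} with $H=\eta K$, we
may assume at a cost $2L^{-K}$ that $\cE\le V^2$, that no event is congested,
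and that fewer than $\eta K$ chains have accidents. By
Lemma~\ref{lem:dichotomy}, at least $K/2-\eta K\ge K/3$ events are then either
relays of chains with an accident, or births with an escorted parent.

Fix this set of events, and the set of first particles of the chains with an
accident. There are at most $2^{m+K}$ choices. Put a pointer on each of these
particles, and move a pointer to the child whenever its particle is the parent
of a centred event. At each of the fixed events, the parent carries a pointer or
is escorted. It thus belongs to a set of at most $2\eta K$ labels, and this set
is determined before the parent is drawn. The probability is therefore at most
$2^{m+K}(2\eta)^{K/3}\le C^mL^{-K/12}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
In case (b) we have $\Pi\le C^mL^{-K/48}$. In case (a) we have
$\Pi\le C^m\eps^{k/60}L^{-K/48}$. For $K\ge4k$ this is the geometric mean of the
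two bounds in Proposition~\ref{prop:probability}, and for $K<4k$ it follows from
the first one.

Insert these bounds in Proposition~\ref{prop:reduction}, and use
$\sum_m(CTK/m)^m\le e^{CTK}$ and $A^k\le e^{TK}$. We obtain $e^{CTK}L^{-K/96}$,
with the additional factor $\eps^{k/120}$ in case (a). Since $T\le c_0\log L$,
we have $e^{CTK}L^{-K/96}\le L^{-K/100}$ once $c_0$ is small.
\end{proof}

\section{Layer Restart and Proof of the Main Theorem}\label{sec:restart}

\subsection{One layer, path by path}

In this subsection time runs forward on a layer $[s_0,s_1]$ of length $\tau$. A
\emph{pruned trajectory} is a hard-sphere motion in which, at some collisions,
one partner is deleted. The other partner is either deflected, with sign $+$, or
not deflected, with sign $-$. The sign of the trajectory is the product of these
signs. We call both collisions and deletions \emph{meetings}.

Each deletion can be moved to a nearby rational time. So by
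Proposition~\ref{prop:flow}, for almost every configuration, the pruned
trajectories of all its subsets are well defined and finite in number.

Fix $k\ge1$ and a Borel function $\phi$ on $\Omega^k$ with $|\phi|\le1$. For a
configuration $Y$ at time $s_0$, let $\Phi(Y)$ be the sum of $\phi$ over the
ordered $k$-tuples of distinct particles at time $s_1$, under the true flow of
$Y$. Let $\Delta(Y)$ be the signed sum of $\phi$ over the pruned trajectories of
$Y$ with exactly $k$ survivors, and over the orderings of the survivors. Let
$\cB_{k,q}$ be the set of $q$-particle configurations that have such a
trajectory.

Read backward, a pruned trajectory with ordered survivors is a history of solid
particles, with a uniquely determined labelling. For symmetric $h$,
Lemma~\ref{lem:flux} therefore gives
\begin{equation}\label{eq:dual}
 \frac{\mu^q}{q!}\int h\,\Delta=\mu^k\int\phi\,Q_{k,q}h,\qquad
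 \frac{\mu^q}{q!}\int_{\cB_{k,q}}|h|\le\mu^k\bigl\|Q^+_{k,q}|h|\bigr\|_1 .
\end{equation}

\begin{lemma}[Pathwise series]\label{lem:pathwise}
For almost every configuration $X$ we have $\Phi(X)=\sum_{Y\subset X}\Delta(Y)$.
Moreover $|\Delta(Y)|\le2^qq^k$ when $|Y|=q$, and for symmetric $h$
\begin{equation}\label{eq:crude}
 \|Q_{k,q}h\|_1\le\mu^{q-k}\frac{2^qq^k}{q!}\|h\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma(s)$ be the sum $\sum_Y\Delta(Y)$ formed for the interval $[s,s_1]$
and the true configuration $X(s)$. Then $\Gamma(s_1)=\Phi(X)$, and $\Gamma$ is
constant between collisions of $X$.

At a collision of $i$ and $j$, consider the subsets that contain both particles
just before it. Keeping both gives the terms that contain both just after it.
Deleting $j$ and deflecting $i$ gives the terms that contain $i$ but not $j$
just after it. Deleting $j$ without deflecting $i$ cancels the terms that
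contain $i$ but not $j$ just before it. The same holds with $i$ and $j$
exchanged, and subsets containing neither are unaffected. So $\Gamma$ does not
jump, and the identity follows.

M\"obius inversion gives
$\Delta(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\Phi(Y')$. This proves the
bound on $\Delta$, and \eqref{eq:crude} follows from \eqref{eq:dual}.
\end{proof}

\begin{lemma}[Witnesses of bounded size]\label{lem:witness}
If $Y\in\cB_{k,q}$ and $q>P'\ge k$, then some subset of $Y$ belongs to
$\cB_{k',q'}$, where $1\le k'\le k$ and $P'<q'\le2P'$.
\end{lemma}

\begin{proof}
Fix a pruned trajectory of $Y$ with $k$ survivors. For a set $B$ of particles
present at time $s$, define its \emph{ancestry} by going back to time $s_0$ and
adding every particle met by a current member. The ancestry of $B$ is the union
of the ancestries of its elements, and the ancestry of the survivors is $Y$.
Deleting each added particle at the meeting where it was added gives a pruned
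trajectory of the ancestry on $[s_0,s]$, with survivors $B$. If $B$ is a single
particle, we may continue it freely up to time $s_1$.

Suppose that the ancestry of a single particle exceeds $P'$ at some time. The
first time this happens, it is the union of two ancestries of size at most $P'$,
and it is the required subset. Otherwise, add the survivors to $B$ one at a time
until the ancestry of $B$ exceeds $P'$.
\end{proof}

\subsection{Iteration over the layers}

Fix $t\in[0,\tf]$ and put
\[
 \ell_0=\lceil L^{1/5}\rceil,\qquad \tau=t/\ell_0,\qquad
 \kappa_\ell=L^{5(\ell_0-\ell)+1},\qquad N=\kappa_0,\qquad
 g_k=\sum_{r=0}^Ng_k^{(r)} .
\]
Then $\tau\le L^{-1/6}$, $3N\le\Lambda$ and $\mu\le e^{dL}$. Summing
\eqref{eq:def-g} over $r$ gives
\begin{equation}\label{eq:approx}
 Dg_k=\cC g_{k+1}-\cC g^{(N)}_{k+1,\{k+1\}},\qquad g_k(0)=f_k(0).
\end{equation}

\begin{proposition}[Comparison]\label{prop:comparison}
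For $0\le\ell\le\ell_0$ and $1\le k\le\kappa_\ell$, we have
$\|f_k(\ell\tau)-g_k(\ell\tau)\|_1\le\eps^{\kappa_\ell}$.
\end{proposition}

\begin{proof}
The case $\ell=0$ is trivial. Assume the claim for some $\ell<\ell_0$, and work
on the layer $[s_0,s_1]=[\ell\tau,(\ell+1)\tau]$. Put $\kappa=\kappa_{\ell+1}$,
$P=L^2\kappa$ and $P'=L^4\kappa$, so that $\kappa_\ell=LP'$. Let $k\le\kappa$.

\emph{Step 1: the true correlations.} We claim that
\begin{equation}\label{eq:true-layer}
 \Bigl\|f_k(s_1)-\sum_{q=k}^PQ_{k,q}f_q(s_0)\Bigr\|_1\le2e^{-P}.
\end{equation}
By Lemma~\ref{lem:pathwise} and \eqref{eq:dual}, we have
$f_k(s_1)=\sum_{q\ge k}Q_{k,q}f_q(s_0)$. If $\mu\le1$, then
\eqref{eq:true-layer} follows at once from \eqref{eq:crude} and $\|f_q\|_1\le1$.
So let $\mu\ge1$, and write $X$ for the random configuration at time $s_0$.

For $k'\le k$ and $P<q\le2P'$, let $\mathcal N_{k',q}$ count the subsets of $X$
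that belong to $\cB_{k',q}$. By the induction hypothesis, \eqref{eq:dual} and
Theorem~\ref{thm:technical}(b),
\[
 \mathbb E\,\mathcal N_{k',q}=\frac{\mu^q}{q!}\int_{\cB_{k',q}}f_q(s_0)
 \le\mu^q\eps^{\kappa_\ell}+\mu^{k}\sum_{r\le N}L^{-(q+r)/100}\le e^{-2q}.
\]
Call $X$ \emph{bad} if some subset belongs to $\cB_{k,q}$ with $q>P'$. By
Lemma~\ref{lem:witness}, this has probability at most $e^{-P'}$.

If $X$ is not bad, then $\Delta(Y)=0$ for all $Y\subset X$ with $|Y|>P'$. If $X$
is bad, we use $|\Phi(X)|\le|X|^k$ and $|\Delta(Y)|\le2^qq^q$. In both cases
\[
 \Bigl|\Phi(X)-\sum_{Y\subset X,\ |Y|\le P}\Delta(Y)\Bigr|
 \le\sum_{P<q\le P'}2^qq^k\,\mathcal N_{k,q}+(8|X|)^P\1_{\rm bad}.
\]
Since $q^k\le\Lambda^\kappa\le e^{q/10}$, the sum on the right has expectation
at most $e^{-P}$. By Lemma~\ref{lem:initial} and the Cauchy--Schwarz inequality,
the last term has expectation at most $(8\mu+16P)^Pe^{-P'/2}\le e^{-P}$. By
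\eqref{eq:dual}, the expectation of the expression inside the absolute value is
$\mu^k$ times the pairing of $\phi$ with the function in \eqref{eq:true-layer}.
Taking the supremum over $\phi$ proves \eqref{eq:true-layer}.

\emph{Step 2: the expansion.} Iterating \eqref{eq:approx} on the layer gives
\[
 g_k(s_1)-\sum_{q=k}^PQ_{k,q}g_q(s_0)
 =I_{k,P+1}[g_{P+1}]-\sum_{q=k+1}^{P+1}I_{k,q}\bigl[g^{(N)}_{q,\{q\}}\bigr].
\]
By Theorem~\ref{thm:technical}(b), the right side has norm at most
\[
 \sum_{r\le N}L^{-(P+1+r)/100}+\sum_{q\le P+1}L^{-(q+N)/100}\le e^{-P}.
\]

\emph{Step 3: the difference.} By \eqref{eq:crude} and the induction hypothesis,
\[
 \sum_{q=k}^P\bigl\|Q_{k,q}(f_q-g_q)(s_0)\bigr\|_1
 \le P(2e)^Pe^{dLP}\eps^{\kappa_\ell}\le e^{-P}.
\]
Altogether $\|f_k(s_1)-g_k(s_1)\|_1\le4e^{-P}\le\eps^\kappa$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
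Let $k\le|\log\eps|\le L=\kappa_{\ell_0}$. Proposition~\ref{prop:comparison}
gives $\|f_k(t)-g_k(t)\|_1\le\eps^L$. Put $E_j=\sum_{r\le N}g^{(r)}_{j,[j]}(t)$.
Then $E_0=1$, and $\|E_j\|_1\le\eps^{j/120}$ for $1\le j\le k$ by
Theorem~\ref{thm:technical}(a). Inverting \eqref{eq:def-centred} gives
\[
 g_k(t,Z_k)=\sum_{J\subset[k]}E_{|J|}(Z_J)\prod_{i\notin J}n(t,z_i).
\]
Since $\|n(t)\|_1=1$, it follows that
\[
 \|f_k(t)-n(t)^{\otimes k}\|_1\le\eps^L+(1+\eps^{1/120})^k-1\le\eps^{1/150}.
\]
As $f_k(t)$ vanishes outside $\cD_k$, inserting $\1_{\cD_k}$ can only decrease
the left side.
\end{proof}

\section{Scope and Further Remarks}\label{sec:scope}

\begin{enumerate}[label=\textup{(\roman*)}]
\item The assumption $d\ge3$ matters only in \eqref{eq:one-segment}. For $d=2$
the free variable of a centred event is one-dimensional, and our covering
argument gives no gain. We make no claim in that case, for which see
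\cite{DHM2}.
\item The time range is set by the comparison of $e^{CTK}$ with $L^{-K/96}$ at
the end of Section~\ref{sec:chains}. The factor $e^{CTK}$ is the price of
leaving particles uncentred, so a longer range would need another idea.
\item The exponent $1/150$ does not depend on the dimension. We have not tried
to optimize it.
\end{enumerate}

\end{document}
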